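\documentclass[11pt]{article}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\softO}{\widetilde O}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal D}
\newcommand{\ceil}[1]{\left\lceil #1\right\rceil}
\newcommand{\floor}[1]{\left\lfloor #1\right\rfloor}

\title{Streaming Hamming Approximation from Approximate Periods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We estimate, to relative error $\eps$, the Hamming distance between a
preprocessed pattern of length $m$ and every window of a streaming text in
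\[
 \min\{\eps^{-2},m\}\cdot2^{O(\sqrt{\log m})}
\]
words of space and worst-case time per symbol. This implies Uzna\'nski's
recent space bounds $\eps^{-8/5}m^{2/5+o(1)}$ and $\eps^{-1}m^{1/2+o(1)}$,
in the same model and within the same time. The space is optimal up to
the subpolynomial factor.

The proof is short and self-contained. One lemma writes every approximate
period of the pattern as a short signed sum of shifts from a small family.
Another gives a linear sketch that can be moved along these shifts.
Nearby alignments can therefore share their sketches.
\end{abstract}

\section{Introduction and results}
\label{sec:introduction}

Let $P\in\Sigma^m$ be a pattern and $T\in\Sigma^n$ a text, both indexed
from zero, and write $T[a:b]$ for $T[a]\cdots T[b-1]$. The distance at
alignment $s$ is
\[
 d_s=\Ham(P,T[s:s+m]),\qquad 0\le s\le n-m.
\]
A streaming matcher reads $T$ from left to right and answers for $s$ as
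soon as it has read $T[s+m-1]$. We want \emph{relative-$\eps$} answers,
meaning that the error is at most $\eps d_s$, also when $d_s=0$.

\paragraph{Model.}
We work in the model of~\cite{Uzn26a}. Here $2\le m\le n$, the alphabet is
$\{0,\ldots,|\Sigma|-1\}$, and $\eps\le1/2$. The numbers $n$, $|\Sigma|$,
and $1/\eps$ are at most polynomial in $m$, and a word has $O(\log(mn))$
bits. A polynomial-time preprocessing phase reads $P$. Whatever it leaves
behind is charged to the space bound, and $P$ cannot be read again.
The text does not depend on the random choices.
\emph{With high probability} means with failure probability at most
$n^{-c}$, for a constant $c$ of our choice.

\begin{theorem}\label{thm:main}
There is a streaming matcher whose space in words and worst-case time per
symbol are both $\min\{\eps^{-2},m\}\cdot2^{O(\sqrt{\log m})}$.
With high probability, all of its answers are relative-$\eps$ estimates.
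\end{theorem}

The main results of Uzna\'nski~\cite[Theorems~1.3 and~1.2]{Uzn26a} follow.

\begin{corollary}\label{cor:main}
With $\eps^{-2}m^{o(1)}$ worst-case time per symbol and with high
probability, one can report relative-$\eps$ estimates
\begin{enumerate}
\item[(a)] at all alignments, in
$\min\{\eps^{-8/5}m^{2/5},\ \eps^{-1}m^{1/2}\}\,m^{o(1)}$ words;
\item[(b)] at all alignments with $d_s\le H$, for a given $1\le H\le m$, in
$\eps^{-1}\sqrt{\min\{m,H/\eps\}}\,m^{o(1)}$ words.
\end{enumerate}
\end{corollary}

\paragraph{Prior bounds.}
Write $\softO$ for bounds up to polylogarithmic factors.
Following Clifford and Starikovskaya~\cite{CS16}, the space was reduced to
$\softO(\eps^{-2}\sqrt m)$ by Starikovskaya, Svagerka, and
Uzna\'nski~\cite{SSU20}, who also read the pattern in one pass, and to
$\softO(\eps^{-3/2}\sqrt m)$ by Chan, Golan, Kociumaka, Kopelowitz, and
Porat~\cite{CGKKP20}. In the other direction, the state after preprocessing
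is a one-way message about $P$. The gap-Hamming lower bound
(see~\cite{JKS08}) thus forces $\Omega(\min\{\eps^{-2},m\})$ bits.

The closest work is~\cite{Uzn26a}, which obtains the exponent $2/5$ by
balancing two matchers. The one for small distances uses a hierarchy of
random primes, an affine-grid sampler, and multi-stream dictionary
matching~\cite{GKP18}. The one for large distances uses Fourier sampling,
accelerated by alphabet hashing and batched nonuniform FFTs. Of these tools
we keep only Fourier sampling. In particular, we neither use nor reprove
the intermediate time--space tradeoff of~\cite[Theorem~1.1]{Uzn26a}.

Our starting point is that two alignments $s$ and $s+\delta$ read the same
text. On their overlap, their error vectors differ by a vector that depends
only on $P$ and $\delta$. If both alignments have few mismatches, this vector
is sparse, that is, $\delta$ is an approximate period. We sketch the errors
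of a few \emph{leading} alignments and correct by such vectors to serve
the others. Frequencies are sampled from the spectra of the sparse
corrections, whereas~\cite{Uzn26a} samples from the spectrum of $P$.
The variance is then governed by the distance instead of by $m$,
so one matcher suffices for all distances.

Several ingredients are borrowed. The sketch combines the random signs of
Alon, Matias, and Szegedy~\cite{AMS99}, Fourier-energy sampling as
in~\cite{CM11} and~\cite[Lemma~2.1]{Uzn26a}, and the P\'olya--Vinogradov
expansion of an interval. Filtering alignments through longer and longer
prefixes is due to Porat and Porat~\cite{PP09}; our prefix lengths form a
Whitney decomposition. That overlapping occurrences give approximate periods
is standard~\cite{CFPSS16}. A few periods or occurrences represent all the
others in the exact encodings of~\cite{CKP19,KNW24}, whose size is at least
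linear in the distance threshold. Sums of approximate periods also give a
reduction to sparse vectors in the offline algorithm of~\cite{Uzn26b}.
We prove everything that we need from these ideas.

Sections~\ref{sec:sketch} and~\ref{sec:periods} contain the two lemmas.
Section~\ref{sec:matcher} builds the matcher for one distance threshold,
and Section~\ref{sec:combining} deduces the results above.
Appendix~\ref{sec:precision} deals with rounding.
Throughout, a quantity is \emph{small} if it is at most
$2^{O(\sqrt{\log m})}$. Thus $\log n$ is small, and so is any fixed
polynomial in small quantities.

\section{A sketch with shifted corrections}
\label{sec:sketch}

An \emph{array} is a map $v:\mathbb Z\to\mathbb R^\Sigma$ supported in
$[-2m,2m)$. Write $\|v\|$ for its Euclidean norm and
$\|v\|_I^2=\sum_{j\in I}\|v(j)\|^2$. A \emph{copy} of an array $D$ is an
array of the form $j\mapsto\pm D(j+t)$. It is specified by the sign, the
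shift $t$, and the name of $D$. We use exact arithmetic in this section.

\begin{lemma}\label{lem:sketch}
Given a family $\cD$ of nonzero arrays and $0<\eta,\gamma\le1/2$, one can
draw a random linear sketch $\Phi$ with the following property.
Fix an array $e$, copies $v_1,\ldots,v_k$ of members of $\cD$, and an
interval $I\subseteq[-2m,2m)$. From $\Phi e$, $I$, and the specifications
of the copies, one can estimate $\|e+v_1+\cdots+v_k\|_I^2$ within
\[
 \eta S^2,\qquad\text{where } S=\|e\|+\|v_1\|+\cdots+\|v_k\|,
\]
except with probability $\gamma$. The total space, the time for this query,
and the time to add a unit vector to $e$ are
$\eta^{-2}\log(1/\gamma)\operatorname{poly}(|\cD|,k,\log m)$.
\end{lemma}

\begin{proof}
Put $N=4m+|\Sigma|$ and view arrays as real functions of a position and a
symbol $(j,c)\in\mathbb Z_N^2$. With $\omega=\exp(2\pi\mathrm i/N)$, define
\[
 \widehat v(\alpha,\beta)=\sum_{j,c}\omega^{\alpha j+\beta c}v(j,c),\qquad
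 B_\theta(v,v')=\sum_{j,c}\omega^{\theta j}v(j,c)v'(j,c).
\]
The indicator of $I$ is $\sum_\theta f_\theta\omega^{\theta j}$, where
$-N/2<\theta\le N/2$ and $f_\theta=N^{-1}\sum_{j\in I}\omega^{-\theta j}$.
Summing this geometric series gives $|f_\theta|\le1/\max\{1,2|\theta|\}$.
For $z=2e+\sum_iv_i$ we have
\begin{equation}
 \Bigl\|e+\sum_iv_i\Bigr\|_I^2
 =\sum_\theta f_\theta\Bigl(B_\theta(e,e)+\sum_iB_\theta(v_i,z)\Bigr).
 \label{eq:expansion}
\end{equation}

Draw the following independently: an index $\theta$ with probability
$p_\theta$ proportional to $1/(1+|\theta|)$; four-wise independent uniform
signs $\sigma(j,c)$, from an $O(\log N)$-bit seed; and, for each $D\in\cD$,
a frequency $\xi_D\in\mathbb Z_N^2$ with
$\Pr[\xi_D=\xi]=|\widehat D(\xi)|^2/(N^2\|D\|^2)$.
One repetition of the sketch consists of
\[
 B_0(\sigma,e),\qquad B_\theta(\sigma,e),\qquad
 \widehat e\bigl(\xi_D+(\theta,0)\bigr)\quad(D\in\cD).
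\]
Writing $\xi_i=\xi_D$ when $v_i$ is a copy of $D$, put
\[
 Y=B_0(\sigma,e)B_\theta(\sigma,e)
   +\sum_i\|v_i\|^2\,
     \frac{\widehat z\bigl(\xi_i+(\theta,0)\bigr)}{\widehat v_i(\xi_i)}.
\]
The transform of $\pm D(\cdot+t)$ is
$\pm\omega^{-\alpha t}\widehat D(\alpha,\beta)$. To compute $Y$, it is
therefore enough to keep the norm of each member of $\cD$ and its
transform at the $2|\cD|$ points $\xi_D$ and $\xi_D+(\theta,0)$.

Condition on $\theta$. By four-wise independence, the first term of $Y$ has
mean $B_\theta(e,e)$. Its absolute second moment is at most $3\|e\|^4$,
since each of the three pairings of four signs contributes at most
$\|e\|^4$. The $i$th summand has $|\widehat v_i|=|\widehat D|$, so by
Parseval's identity its mean is
\[
 N^{-2}\sum_\xi\overline{\widehat v_i(\xi)}\,
       \widehat z\bigl(\xi+(\theta,0)\bigr)=B_\theta(v_i,z),
\]
and its absolute second moment is at most
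$\|v_i\|^2N^{-2}\sum_\xi|\widehat z(\xi)|^2=\|v_i\|^2\|z\|^2$.
As $\|z\|\le2S$, the triangle inequality in $L^2$ gives $\E|Y|^2=O(S^4)$.

By~\eqref{eq:expansion}, $\operatorname{Re}(f_\theta Y/p_\theta)$ is an
unbiased estimate. Its variance is $O(S^4\log^2N)$ because
$|f_\theta|/p_\theta=O(\log N)$. Return the median of $O(\log(1/\gamma))$
means, each of $O(\eta^{-2}\log^2N)$ independent repetitions.
\end{proof}

\section{A small family of approximate periods}
\label{sec:periods}

Fix an integer threshold $1\le K\le2m$. Extend the pattern by $P[j]=0$ for
$j\ge m$. Let $x(j),y(t)\in\mathbb R^\Sigma$ be the unit vectors of the
symbols $P[j]$ and $T[t]$, so that $\|y(t)-x(j)\|^2$ is two for a mismatch
and zero for a match. For $0\le\delta\le m$ and $r\ge0$, define the
\emph{lifetime}
\[
 L_r(\delta)=\max\bigl\{\ell\le m:
   \Ham(P[0:\ell],P[\delta:\delta+\ell])\le2^{r+2}K\bigr\}.
\]
For $g\ge g'$, a mismatch between $P[j]$ and $P[j+g-g']$ forces one of them
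to differ from $P[j+g]$. Hence, for all $g,g'\in[0,m]$,
\begin{equation}
 L_{r+1}(|g-g'|)\ge\min\{L_r(g),L_r(g')\}-|g-g'|.   \label{eq:difference}
\end{equation}
We use this to reduce any shift greedily by long-lived shifts of almost
the same size.

\begin{lemma}\label{lem:periods}
In polynomial time one can compute a small family $\cD$ of nonzero arrays
with entries in $\{0,\pm1\}$, a small set of integers $\Lambda$ with
$\{0,m\}\subseteq\Lambda\subseteq[0,m]$, a number $M\ge2K$ with $M/K$ small,
and a table of small size. Given $0\le\delta\le m$, the table yields in
small time a number $\rho(\delta)\in\Lambda$ and a small list of copies of
members of $\cD$. These copies are supported in $[-2\delta,m)$, their norms
add up to at most $\sqrt M$, and, with $u_\delta$ denoting their sum,
\begin{enumerate}
\item[(a)] $u_\delta(j)=x(j+\delta)-x(j)$ for $0\le j<\rho(\delta)-2\delta$;
\item[(b)] $\rho(\delta)\ge L_0(\delta)-\delta$.
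\end{enumerate}
\end{lemma}

\begin{proof}
Put $h=1+\ceil{\sqrt{\log_2m}}$. Group the integers in $[1,m]$ by their
binary length and their leading $h+1$ bits. There are $O(2^h\log m)$
groups, and members $g,\delta$ of one group satisfy
$|g-\delta|\le2^{-h}\delta$. For each group and each $0\le r<h$, tabulate a
member $g$ that maximizes $L_r(g)$, together with this lifetime. Define
\[
 D_{r,g}(j)=x(j+g)-x(j)\quad\text{for }0\le j<L_r(g),
\]
and $D_{r,g}(j)=0$ elsewhere. Then $\|D_{r,g}\|^2\le2^{h+2}K$.
Let $\cD$ consist of these arrays, omitting zero arrays here and in the
lists below. Let $\Lambda$ consist of $0$, $m$, and the tabulated lifetimes,
and put $M=h^22^{h+2}K$.

Start from $\delta_0=\delta$. While $\delta_r>0$, let $g_r$ be the table
entry for $r$ and the group of $\delta_r$, and put
$\delta_{r+1}=|\delta_r-g_r|\le2^{-h}\delta_r$. Since $2^{h^2}>m$, this
stops within $h$ steps. Since $h\ge2$ and $g_r\le\delta_r+\delta_{r+1}$,
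\[
 \delta=\sum_r\pm g_r,\qquad \sum_{r\ge1}\delta_r\le\delta/3,\qquad
 \sum_rg_r\le2\delta.
\]
Put $\rho(\delta)=\min_rL_r(g_r)$, with $\rho(0)=m$.
The choice of $g_r$ gives $L_r(g_r)\ge L_r(\delta_r)$,
so~\eqref{eq:difference} gives
$L_{r+1}(\delta_{r+1})\ge L_r(\delta_r)-\delta_{r+1}$.
By induction, $L_r(g_r)\ge L_0(\delta)-\delta_1-\cdots-\delta_r$,
which proves~(b).

For~(a), walk from $0$ to $\delta$ by the steps $\pm g_r$, taking the
positive steps first. The walk stays in $[0,2\delta]$. If $t_r$ is the
smaller endpoint of the step $\pm g_r$, then
\[
 x(j+\delta)-x(j)=\sum_r\pm\bigl(x(j+t_r+g_r)-x(j+t_r)\bigr).
\]
For $0\le j<\rho(\delta)-2\delta$, the $r$th term equals
$\pm D_{r,g_r}(j+t_r)$. These at most $h$ copies form the list.
\end{proof}

\section{The threshold matcher}
\label{sec:matcher}

\begin{proposition}\label{prop:threshold}
For every integer $1\le K\le2m$, there is a streaming matcher with space and
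worst-case time per symbol $\eps^{-2}2^{O(\sqrt{\log m})}$ that either
rejects or returns an estimate at each alignment. With high probability,
every returned estimate is within $\eps K/4$ of $d_s$, and no alignment
with $d_s\le K$ is rejected.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:periods}. We cut the pattern into stages that get
shorter near $\Lambda$. The purpose is that a value $\rho(\delta)$ that
almost reaches a long stage must lie well beyond it.
Starting from $a_0=0$, put
\[
 w_i=\floor{\dist(a_i,\Lambda)/16},\qquad
 a_{i+1}=\min\{m,\ a_i+2w_i+1\},\qquad b_i=a_{i+1}+w_i.
\]
In stage $i$, one sketch of the pattern positions $[a_i,b_i)$ will serve
$w_i+1$ consecutive alignments. As $m\in\Lambda$, the minimum matters only
when $a_i=m$. Let $q$ be the first index with $a_q=m$; note that
$w_0=w_q=0$. For each $r\ge0$, only $O(|\Lambda|)$ of the $a_i$ have
$\dist(a_i,\Lambda)\in[2^r,2^{r+1})$. So $q=O(|\Lambda|\log m)$ is small.
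We also have
\begin{equation}
 w_i\le2w_{i+1}+1,\qquad b_i\le a_{i+2}\le b_{i+1},\qquad
 w_i+w_{i+1}\le a_i.                                  \label{eq:grid}
\end{equation}
The first two claims are trivial if $w_i=0$. Otherwise
$\dist(a_{i+1},\Lambda)\ge13w_i$, so $a_{i+1}<m$ and
$w_{i+1}\ge\floor{w_i/2}$, which gives both. For the third,
$0\in\Lambda$ gives $w_i+w_{i+1}\le(a_i+a_{i+1})/16<a_i+1$.

\paragraph{The estimator.}
For $0\le i\le q$, an \emph{$i$-chain} for $s$ is a sequence of text
positions $s_0,\ldots,s_i,s_{i+1}=s$ whose gaps
$\delta_\ell=s_{\ell+1}-s_\ell$ satisfy
\begin{equation}
 0\le\delta_\ell\le w_\ell,\qquad
 \rho(\delta_\ell)\ge b_\ell+2\delta_\ell\qquad(0\le\ell\le i).
                                                      \label{eq:chain}
\end{equation}
Let $e_\ell(j)=y(s_\ell+j)-x(j)$ for $a_\ell\le j<b_\ell$, and
$e_\ell(j)=0$ elsewhere. For $\ell\le i$ and every text position $t\ge s$
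in $[s_\ell+a_\ell,s_\ell+b_\ell)$,
\begin{equation}
 y(t)-x(t-s)=e_\ell(t-s_\ell)+\sum_{k=\ell}^iu_{\delta_k}(t-s_{k+1}).
                                                      \label{eq:transfer}
\end{equation}
Indeed, $0\le t-s_{k+1}<b_\ell\le b_k$. By Lemma~\ref{lem:periods}(a), the
$k$th term is $x(t-s_k)-x(t-s_{k+1})$, and the sum telescopes.

Let $d_s^{(i)}$ count the mismatches of alignment $s$ in its first
$a_i-w_i$ positions, so that $d_s^{(q)}=d_s$. The consecutive intervals
\[
 [s_\ell+a_\ell,\ s_{\ell+1}+a_{\ell+1})
 \subseteq[s_\ell+a_\ell,\ s_\ell+b_\ell),\qquad 0\le\ell<i,
\]
cover $[s,s+a_i-w_i)$ and cut it into at most $i$ parts. On part $\ell$, the
squared norm of~\eqref{eq:transfer} is a query of Lemma~\ref{lem:sketch} to
$\Phi e_\ell$, in the coordinate $j=t-s_\ell$. All supports stay in
$[-2m,2m)$ because $\sum_kw_k\le m$. Half the sum of the answers is our
estimate $Z$ of $d_s^{(i)}$. A query with no copies estimates
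$\|e_\ell\|^2$.

We use a single map $\Phi$, with $\eta=\eps K/(4(q+5)^3M)$.
For the fixed $P$ and $T$, all possible chains give $n^{O(q)}$ queries.
With a suitable $\gamma=n^{-O(q)}$, all of them succeed together with high
probability, so the algorithm may choose its chains adaptively.
Allowing for rounding (Appendix~\ref{sec:precision}), we assume from now on
that every query has error at most $\eta(S^2+1)$.

\paragraph{Streaming implementation.}
Time $\tau$ is the moment when $\tau$ symbols have been read.
Some alignments become \emph{$i$-leaders}. An $i$-leader $s_i$ is created at
time $s_i+a_i$ and deleted after time $s_i+b_i$. It holds positions
$s_0,\ldots,s_i$ and its own sketches of $e_0,\ldots,e_i$. The sketch of
$e_\ell$ starts from the precomputed sketch of $-x$ restricted to
$[a_\ell,b_\ell)$. It receives the text symbols in its range as they arrive,
and is complete at time $s_\ell+b_\ell$.

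At each time $\tau\ge0$, update all incomplete sketches and make $\tau$ a
$0$-leader. Then, for $i=0,\ldots,q$ in this order, examine the alignment
$s=\tau-a_{i+1}$ if it is nonnegative. It \emph{passes stage $i$} if
\begin{enumerate}
\item[(T1)] there is an $i$-leader whose positions, followed by $s$, form
an $i$-chain;
\item[(T2)] $i=0$, or the estimate of $\|e_{i-1}\|^2$ is at most $10M$; and
\item[(T3)] the estimate $Z$ of $d_s^{(i)}$ is at most $2K$.
\end{enumerate}
The sketches used here are complete, since $s_\ell+b_\ell\le s+a_{i+1}$ for
$\ell<i$ by~\eqref{eq:grid}. If $s$ passes a stage $i<q$ and there is no
$(i+1)$-leader in $[s-w_{i+1},s)$, then $s$ becomes an $(i+1)$-leader.
It duplicates the positions and sketches of the $i$-leader, complete or not,
appends $s_{i+1}=s$, and starts the sketch of $e_{i+1}$.
Stage $q$ examines $s$ at time $s+m$. Return $Z$ if $s$ passes it, and
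reject otherwise.

\paragraph{Accuracy.}
We claim that (T1) and (T2) imply
\begin{equation}
 |Z-d_s^{(i)}|\le\eps K/4.                            \label{eq:accuracy}
\end{equation}
Every $e_\ell$ with $\ell<i$ satisfied (T2) when $s_{\ell+2}$ was examined
in stage $\ell+1$. As $\eta\le1/10$, this forces $\|e_\ell\|\le4\sqrt M$.
Each query for $Z$ adds at most $q+1$ lists from Lemma~\ref{lem:periods}, so
it has $S\le(q+5)\sqrt M$. The error of $Z$ is thus at most
$q\eta(q+5)^2M\le\eps K/4$. The case $i=q$ is the required accuracy of the
returned estimates.

\paragraph{Close alignments pass.}
Let $d_s\le K$. We show by induction on $i$ that $s$ passes stage $i$.
There is an $i$-leader $s_i$ with $\delta=s-s_i\in[0,w_i]$, either because
$i=0$ or because $s$ passed stage $i-1$. Its earlier gaps already
satisfy~\eqref{eq:chain}, so (T1) requires only
$\rho(\delta)\ge b_i+2\delta$. For $\delta=0$ this reads $m\ge b_i$.
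Otherwise $w_i\ge1$ and $i\ge1$. The leader passed stage $i-1$, so
by~\eqref{eq:accuracy} it has at most $3K$ mismatches in its first
\[
 a_{i-1}-w_{i-1}\ge a_i-3w_{i-1}-1\ge a_i-10w_i
\]
positions, where the last step uses~\eqref{eq:grid}.
The symbol $T[s+j]$ faces $P[j]$ in alignment $s$ and $P[j+\delta]$ in
alignment $s_i$. Hence $P[j]\ne P[j+\delta]$ for at most $4K$ indices
$0\le j<a_i-11w_i$, and Lemma~\ref{lem:periods}(b) gives
$\rho(\delta)\ge a_i-12w_i$. But $\rho(\delta)\in\Lambda$ is at distance at
least $16w_i$ from $a_i$. Therefore
$\rho(\delta)\ge a_i+16w_i\ge b_i+2\delta$, which proves (T1).

For (T2), let $\ell=i-1\ge0$. By~\eqref{eq:grid}, $s-s_\ell\le a_\ell$ and
$b_\ell\le m$, so the whole range $[s_\ell+a_\ell,s_\ell+b_\ell)$ lies in
$[s,s+m)$. Then~\eqref{eq:transfer} gives
$\|e_\ell\|\le\sqrt{2K}+2\sqrt M\le3\sqrt M$, and the estimate of
$\|e_\ell\|^2$ is at most $10M$. Finally, (T3) follows
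from~\eqref{eq:accuracy} and $d_s^{(i)}\le K$.

\paragraph{Resources.}
Distinct $i$-leaders are more than $w_i$ apart, and each lives for
$b_i-a_i\le3w_i+1$ steps. So each stage has $O(1)$ leaders at any time,
whatever the random choices. We store $O(q^2)$ sketches and perform
$O(q^2)$ updates, duplications, and queries per symbol.
The quantities $q$, $|\cD|$, $\eps/\eta$, $\log(1/\gamma)$, and the number
of copies in a query are all small. Lemma~\ref{lem:sketch} gives the claimed
space and time.
\end{proof}

\section{Combining the thresholds}
\label{sec:combining}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $\eps^{-2}>m$, keep the pattern and the last $m$ symbols and count the
mismatches at each step. Otherwise run Proposition~\ref{prop:threshold} for
all powers of two $K\le2m$. At each alignment take the estimate of the least
$K$ that does not reject, and replace it by zero if it is below $1/2$.
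Suppose that all these matchers succeed. If $d_s\ge1$, then $K<2d_s$, so the
estimate is within $\eps d_s/2$ of $d_s$ and is at least $3/4$.
If $d_s=0$, then $K=1$, the estimate is at most $1/8$, and we report zero.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Part~(a) holds because $\min\{\eps^{-2},m\}$ is at most each of the weighted
geometric means $\eps^{-8/5}m^{1/5}$ and $\eps^{-1}m^{1/2}$.
For~(b), use accuracy $\eps'=\max\{\eps,1/(3H)\}$. If $\eps'>\eps$, round
each answer to the nearest integer, which recovers every $d_s\le H$ exactly.
The space bound follows from
$(\eps')^{-2}\le\eps^{-3/2}\sqrt{3H}$ and
$\min\{(\eps')^{-2},m\}\le\eps^{-1}\sqrt m$.
\end{proof}

Both lemmas preprocess the pattern offline. We do not know whether one pass
over the pattern suffices, or whether the factor $2^{O(\sqrt{\log m})}$ can
be made polylogarithmic.

\appendix
\section{Finite precision}
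\label{sec:precision}

The map $\Phi$ of Section~\ref{sec:matcher} uses polynomially many samples
$\theta$ and $\xi_D$, each from a distribution on at most $N^2$ points.
Fix a large constant $C$. In polynomial time, preprocessing can compute each
distribution and round it to dyadic probabilities within total variation
distance $n^{-C}$. The actual samples can then be coupled to equal the ideal
ones with high probability. Moreover, $\|D\|\ge1$ gives
$\Pr[|\widehat D(\xi_D)|<n^{-C}]\le n^{-2C}$, so with high probability all
reciprocals $1/\widehat D(\xi_D)$ are polynomially bounded. These two events
depend only on the samples, so their failure probabilities are paid once and
not for each query.

All sketched arrays have entries in $\{0,\pm1\}$. On the two events, each
mean in Lemma~\ref{lem:sketch} is therefore obtained from polynomially bounded
numbers by a constant number of nested operations, each a sum of polynomial
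length or a product of two factors. Such a computation amplifies absolute
errors only polynomially, and a median does not amplify them. Since $1/\eta$
is polynomially bounded, fixed-point numbers with $O(\log n)$ bits keep the
numerical error of every query below $\eta$. A power of $\omega$ is evaluated
to this precision in polylogarithmic time, by reducing its exponent modulo
$N$ and summing a Taylor series.

\end{document}
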